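\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathbf{I}_1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Riesz potential estimates with slow growth]{Riesz potential estimates for elliptic equations\\ with slow growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the flux of a solution to $-\dv\big(g(|Du|)Du/|Du|\big)=\mu$ is bounded pointwise by the Riesz potential of the measure $\mu$, plus a local average, whenever $g'$ is positive and doubling. Uniform ellipticity is not required. The result covers nearly linear growth, the prescribed mean curvature equation, and the $p$-Laplacian with a constant that stays bounded as $p\to1$.
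\end{abstract}

\maketitle

\section{Prologue}

The gradient of a solution to the Poisson equation is controlled, point by point, by the Riesz potential of the datum. We ask whether the same is true for the equation
\begin{equation}\label{eq}
-\dv A(Du)=\mu\quad\text{in }\Omega\subset\R^n,\qquad A(\xi)=g(|\xi|)\frac{\xi}{|\xi|},
\end{equation}
which is associated with the energy integral $\int G(|Du|)\,dx$, $G(t)=\int_0^tg$. Here $n\ge2$ and $\mu$ is a signed Radon measure. The natural estimate concerns the modulus of the \emph{flux} $A(Du)$:
\begin{equation}\label{main}
g(|Du(x)|)\le C\,\I^\mu(x,R)+\frac{C}{|B_R|}\int_{B_R(x)}g(|Du|)\,dy,
\end{equation}
where
\[
\I^\mu(x,R)=\int_0^R\frac{|\mu|(B_r(x))}{r^{n-1}}\,\frac{dr}{r}
\]
is the truncated Riesz potential. The matrix $DA(\xi)$ has the eigenvalue $g'(|\xi|)$ in the direction of $\xi$ and the eigenvalue $g(|\xi|)/|\xi|$ in the orthogonal directions. Thus the equation is \emph{uniformly elliptic} when
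\begin{equation}\label{unif}
0<i_g\le\frac{tg'(t)}{g(t)}\le s_g<+\infty\qquad\forall\,t>0 .
\end{equation}
The model is the $p$-Laplacian, with $g(t)=t^{p-1}$ and $i_g=s_g=p-1$.

For operators of $p$-Laplacian type, gradient bounds by $\I^\mu$ are due to Mingione \cite{Min} for $p=2$, to Duzaar--Mingione \cite{DM} for $2-\frac1n<p<2$, to Kuusi--Mingione \cite{KM} for $p>2$, and to Dong--Zhu \cite{DZ} for $\frac32<p\le 2-\frac1n$. Nguyen--Phuc \cite{NP} reached every $p>1$ with a nonlinear potential. For each fixed $p>1$, De Filippis--Kuusi--Mingione \cite{DKM} recently obtained Calder\'on--Zygmund estimates for the derivatives of the flux. Beyond powers, Baroni proved the Riesz potential bound under \eqref{unif} with $i_g\ge1$ \cite{Ba15}, and later for double phase operators \cite{Ba26}. See also Chlebicka--Kim--Weidner \cite{CKW} for systems and Li--Zhang \cite{LZ} for singular Orlicz growth. In all these works the energy grows at least like a power greater than $1$, and the constants depend on that power.

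\emph{Slow growth} falls outside this framework. The ratio in \eqref{unif} decays like $1/\log t$ for the \emph{nearly linear} integrand $t\log(1+t)$, and like $t^{-2}$ for the area integrand. The homogeneous equation is well studied: we refer to Bombieri--De Giorgi--Miranda \cite{BDM}, Fuchs--Mingione \cite{FM}, Marcellini--Papi \cite{MP} and, for nonautonomous integrands, to \cite{DFM,DDH}. Eleuteri--Perrotta--Treu \cite{EPT} allow certain lower order terms which are Lipschitz continuous in $u$. For rough data, Lipschitz continuity under the borderline assumption $\mu\in L^{n,1}$ was obtained by Cianchi--Maz'ya \cite{CM} under \eqref{unif}, and by Beck--Mingione \cite{BM} and Bella--Sch\"affner \cite{BS} for nonuniformly elliptic problems, again with growth above a superlinear power. To our knowledge, the validity of \eqref{main} under slow growth has remained open, even for $G(t)=t\log(1+t)$.

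In this paper we prove \eqref{main} \emph{with no lower bound on the ratio $tg'/g$}. We assume only that $g'$ is positive and doubling, and $C$ depends only on $n$ and on the doubling constant. The usual proofs compare $u$ with solutions of the homogeneous equation and use the decay of the oscillation of their gradients. The constants in that decay estimate depend on $i_g$, so we argue differently and do not use it.

\section{Introduction and statement of the main results}\label{S2}

We assume that $g\in C([0,+\infty))\cap C^1((0,+\infty))$ and that, for some $\Lambda\ge1$,
\begin{equation}\label{H}
g(0)=0,\qquad 0<g'(t)\le\Lambda\,g'(\tau)\quad\text{whenever }\ \tfrac12\le t/\tau\le2 .
\end{equation}
The function $g$ may be bounded. A \emph{weak solution} of \eqref{eq} is a distributional solution $u\in W^{1,1}_{\rm loc}(\Omega)$ with $G(|Du|)\in L^1_{\rm loc}(\Omega)$.

\begin{theorem}[general growth]\label{T}
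Let $g$ satisfy \eqref{H}, let $\mu$ be a signed Radon measure and let $u$ be a weak solution of \eqref{eq}. Then \eqref{main} holds for almost every $x\in\Omega$ and every $R<\operatorname{dist}(x,\partial\Omega)$, with a constant $C$ depending only on $n$ and $\Lambda$.
\end{theorem}

When the energy is superlinear, however slightly, a bound on the flux is a bound on the gradient.

\begin{corollary}[Lipschitz continuity]\label{C1}
Let $g$ be unbounded and satisfy \eqref{H}. If $\mu$ belongs to the Lorentz space $L^{n,1}_{\rm loc}(\Omega)$, in particular if $\mu\in L^r_{\rm loc}(\Omega)$ for some $r>n$, then every weak solution of \eqref{eq} is locally Lipschitz continuous.
\end{corollary}

A general measure does not admit solutions of finite energy. Following Boccardo--Gallou\"et \cite{BG}, we call $u$ an \emph{approximable solution}, with generalized gradient $Du$, if there are weak solutions $u_k$ with data $\mu_k$ such that $u_k\to u$ and $Du_k\to Du$ almost everywhere, $A(Du_k)\to A(Du)$ in $L^1_{\rm loc}(\Omega)$, $\mu_k\rightharpoonup\mu$ locally as measures, and
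\begin{equation}\label{limsup}
\limsup_{k\to\infty}|\mu_k|(B)\le|\mu|(\overline B)\qquad\text{for every ball }B\Subset\Omega .
\end{equation}

\begin{corollary}[measure data]\label{C2}
Under \eqref{H}, the conclusion of Theorem \ref{T} holds for every approximable solution. If $g$ is unbounded, $\Omega$ is bounded and $|\mu|(\Omega)<\infty$, then an approximable solution exists whose truncations belong to $W^{1,1}_0(\Omega)$.
\end{corollary}

Existence results of this kind are known in greater generality \cite{ACCZ}. We include the statement to show that \eqref{main} applies to every finite measure.

The core of the proof is a stability property of the Lipschitz constant, Lemma \ref{key}. Take two solutions $u,v$ of the homogeneous equation in the unit ball, with $|Dv|\le L$, and suppose that the flux of $A(Du)-A(Dv)$ through each level set of $u-v$ is at most $\delta$. Then
\[
g(|Du(0)|)\le g(L)+C\delta .
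\]
Since the coefficient of $g(L)$ is exactly one, these inequalities can be summed over dyadic scales. The need to avoid a multiplier at each scale also appears in \cite{LMZ}, for Hessian equations.

To prove the lemma we compare $u$ with two inf-convolutions. The first has a concave kernel, in the spirit of Ishii--Lions \cite{IL}, and the second is a distance function. Each of them carries a Sobolev inequality which, like that of Michael--Simon \cite{MS}, is adapted to the level surfaces. We derive it by applying an inequality of Serre \cite{Se} to the energy-momentum tensor. De Giorgi's truncation method then works in thin layers, whose thickness compensates exactly for the loss of ellipticity.

Section \ref{S3} contains examples and Section \ref{S4} the Sobolev inequality. The a priori estimates are in Section \ref{S5}. In Section \ref{S6} we remove the smoothness assumptions.

\section{Examples}\label{S3}

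Condition \eqref{H} holds with $\Lambda=2^\beta$ if $g(0)=0$, $g'>0$ and $t|g''(t)|\le\beta g'(t)$. It is preserved, with the same $\Lambda$, by sums and by the changes $g(t)\mapsto c_1g(c_2t)$.

\begin{example}
Let $G(t)=t\log(1+t)$. Then $g'(t)=(1+t)^{-1}+(1+t)^{-2}$, so that $\Lambda=4$. Since $\log(1+t)\le g(t)\le2\log(1+t)$, Theorem \ref{T} and Jensen's inequality give
\[
1+|Du(x)|\le\exp\big(C\,\I^\mu(x,R)\big)\Big(1+\frac1{|B_R|}\int_{B_R(x)}|Du|\,dy\Big)^{C},\qquad C=C(n).
\]
The exponential cannot be avoided. Let $\mu\ge0$ be bounded, radial and supported in $B_\varepsilon(0)$. For $|x|\ge2\varepsilon$ the radial solution in $\R^n$ satisfies $g(|Du(x)|)=\mu(\R^n)\,|x|^{1-n}/|\partial B_1|$. This is comparable with the limit of the right hand side of \eqref{main} as $R\to\infty$.
\end{example}

\begin{example}
For $g(t)=\log^\beta(1+t)$, $\beta>0$, we can take $\Lambda=2^{1+|\beta-1|}$. For the $k$-th iterate of the function $\log(1+t)$ we can take $\Lambda=2^k$. Corollaries \ref{C1} and \ref{C2} apply in both cases.
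\end{example}

\begin{example}
For $g(t)=t^{p-1}$ and $1<p\le2$ we can take $\Lambda=2$. Thus the solutions of $-\Delta_pu=\mu$ satisfy
\[
|Du(x)|^{p-1}\le C(n)\,\I^\mu(x,R)+\frac{C(n)}{|B_R|}\int_{B_R(x)}|Du|^{p-1}\,dy ,
\]
with a constant \emph{independent of $p$}.
\end{example}

\begin{example}
The prescribed mean curvature equation corresponds to $g(t)=t/\sqrt{1+t^2}$, with $\Lambda=8$. Every solution in $W^{1,1}_{\rm loc}(\Omega)$ satisfies
\[
\frac{|Du(x)|}{\sqrt{1+|Du(x)|^2}}\le C(n)\,\I^\mu(x,R)+\frac{C(n)}{|B_R|}\int_{B_R(x)}\frac{|Du|}{\sqrt{1+|Du|^2}}\,dy .
\]
Theorem \ref{T} also applies to the integrands of linear growth with $g'(t)=(1+t)^{-\beta}$, for every $\beta>1$. When $g$ is bounded, the estimate controls the gradient only at the points where its right hand side is smaller than $\sup g$.
\end{example}

\section{Sobolev lemma}\label{S4}

We begin with some consequences of \eqref{H}. Integrating $g'$ over the upper half of $[L,M]$ we obtain
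\begin{equation}\label{g1}
(M-L)\,g'(M)\le2\Lambda\,\big(g(M)-g(L)\big),\qquad 0\le L<M .
\end{equation}
The choice $L=0$ gives $tg'(t)\le2\Lambda g(t)$, and therefore
\begin{equation}\label{g2}
g(\lambda t)\ge\lambda^{2\Lambda}g(t)\quad(0\le\lambda\le1),\qquad G(t)\le tg(t)\le(1+2\Lambda)G(t).
\end{equation}
Since $g'\le\Lambda g'(L+d)$ in $[L+d,L+2d]$, \eqref{g1} also gives
\begin{equation}\label{g3}
g(L+2d)-g(L)\le(1+2\Lambda^2)\big(g(L+d)-g(L)\big),\qquad L\ge0,\ d>0 .
\end{equation}

We say that $g$ is \emph{regular} if it satisfies \eqref{H}, is smooth, and $g'$ is constant near $0$ and near $+\infty$. In this case $A$ is smooth and the eigenvalues of $DA$ lie between two positive constants. These constants will never enter the estimates. In this section and in the next one $g$ is regular.

We use the following special case of \cite[Theorem 2.3]{Se}: if $Q$ is a compactly supported Lipschitz field of symmetric positive semidefinite $n\times n$ matrices, then
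\begin{equation}\label{serre}
\int_{\R^n}(\det Q)^{\frac1{n-1}}\,dx\le C(n)\Big(\int_{\R^n}|\dv Q|\,dx\Big)^{\frac n{n-1}} .
\end{equation}
For a locally semiconcave function $q$, we denote by $D^2q$ its pointwise Hessian, which exists almost everywhere by Alexandrov's theorem. By a \emph{test function} in an open set $O$ we mean a nonnegative Lipschitz function with compact support in $O$.

\begin{lemma}[Sobolev inequality]\label{sob}
Let $q$ be locally semiconcave in $O$ and let $\tr(DA(Dq)D^2q)\le K$ a.e., for some $K\in\R$. Then every test function $\varphi$ satisfies
\begin{equation}\label{super}
\int\big(A(Dq)\cdot D\varphi+K\varphi\big)\,dx\ge0 .
\end{equation}
Assume moreover that $K\ge0$ and that, for some $h,c_0\in(0,1]$ and $\bar\rho\in[1,2]$,
\[
1\le|Dq|\le\bar\rho\ \text{ a.e.},\qquad c_0\le g(1)\le1,\qquad g(\bar\rho)-g(1)\le h/c_0 .
\]
Set $\nu=Dq/|Dq|$, $P=I-\nu\otimes\nu$ and
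\[
\N(\varphi)=\int\big(|PD\varphi|+h|D\varphi|\big)\,dx+\int\big(A(Dq)\cdot D\varphi+2K\varphi\big)\,dx .
\]
Then, with $C=C(n,c_0)$,
\begin{equation}\label{sobolev}
\int\varphi\,dx\le C\Big(\frac{|\{\varphi>0\}|}{h}\Big)^{\frac1n}\N(\varphi).
\end{equation}
\end{lemma}

\begin{proof}
Let $q_\varepsilon$ be a mollification of $q$ and let $F_\varepsilon=\dv A(Dq_\varepsilon)$. On the support of $\varphi$ the matrices $D^2q_\varepsilon$ are uniformly bounded from above, and $Dq_\varepsilon\to Dq$, $D^2q_\varepsilon\to D^2q$ a.e. By dominated convergence $(F_\varepsilon-K)_+\to0$ in $L^1$ there. This gives \eqref{super}. If $K\ge0$, then $|F_\varepsilon|\le2K+2(F_\varepsilon-K)_+-F_\varepsilon$, and so
\begin{equation}\label{Feps}
\limsup_{\varepsilon\to0}\int\varphi|F_\varepsilon|\,dx\le\int\big(A(Dq)\cdot D\varphi+2K\varphi\big)\,dx .
\end{equation}
For $|\xi|\le\bar\rho$ consider the symmetric matrix
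\[
Q(\xi)=\big(G(|\xi|)+\bar\rho g(\bar\rho)-G(\bar\rho)+h\big)I-A(\xi)\otimes\xi .
\]
Its eigenvalue in the direction of $\xi$ is $h+\int_{|\xi|}^{\bar\rho}tg'(t)\,dt$, and the other eigenvalues exceed this one by $|\xi|g(|\xi|)$. Hence $Q(\xi)$ is positive definite, and
\[
\det Q(Dq)\ge c_0^{n-1}h,\qquad |Q(Dq)D\varphi|\le C\big(|PD\varphi|+h|D\varphi|\big).
\]
Differentiation gives $\dv Q(Dq_\varepsilon)=-F_\varepsilon Dq_\varepsilon$. We apply \eqref{serre} to $\varphi\,Q(Dq_\varepsilon)$ and let $\varepsilon\to0$. By \eqref{Feps} we get $h^{1/n}\|\varphi\|_{L^{n/(n-1)}}\le C\N(\varphi)$, and \eqref{sobolev} follows from H\"older's inequality.
\end{proof}

\begin{lemma}\label{dg}
Under all the assumptions of Lemma \ref{sob}, let $\zeta$ be such that $\varphi_k=(\zeta-k)_+$ is a test function for every $k>0$. Assume that, for some $a,c_1,C_1>0$,
\[
\sup\zeta\ge c_1a,\qquad \N(\varphi_k)\le C_1a\,|\{\zeta>k\}|\quad\forall\,k>0 .
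\]
Then $\int\varphi_{c_1a/2}\,dx\ge c\,ah$, with $c=c(n,c_0,c_1,C_1)>0$.
\end{lemma}

\begin{proof}
The function $y(k)=\int\varphi_k\,dx$ is positive in $(0,c_1a)$, and $y'(k)=-|\{\zeta>k\}|$ a.e. By \eqref{sobolev}, $y\le Cah^{-1/n}(-y')^{(n+1)/n}$, that is,
\[
\big(y^{\frac1{n+1}}\big)'\le-c\,h^{\frac1{n+1}}a^{-\frac n{n+1}} .
\]
It remains to integrate over $(c_1a/2,c_1a)$.
\end{proof}

\section{A priori estimates}\label{S5}

In this section a \emph{solution in $\overline B_r$} is a smooth solution of $\dv A(Du)=0$ in a neighbourhood of $\overline B_r=\overline{B_r(0)}$. We write
\[
t=|Du|,\qquad s=g(t),\qquad Du=t\,\nu_u,\qquad\sigma=A(Du)=s\,\nu_u ,
\]
where $\nu_u$ is a unit vector, chosen arbitrarily if $t=0$. For unit vectors $\nu,\nu'$ and real numbers $s,\bar s,\tau,\rho$ we have the identity
\begin{equation}\label{id}
(s\nu'-\bar s\nu)\cdot(\tau\nu'-\rho\nu)=(s-\bar s)(\tau-\rho)+(s\rho+\bar s\tau)(1-\nu\cdot\nu').
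\end{equation}
Let $u$ be a solution in $\overline B_1$ with $s\le1$, and let $b$ be bounded, nondecreasing and Lipschitz. Testing the equation with $b(u)$ times a cut-off function we obtain
\begin{equation}\label{flux}
\int_{B_{1/2}}s\,|D(b(u))|\,dx\le C(n)\sup|b| .
\end{equation}

The first lemma turns a large gradient at one point into a large increment of $u$.

\begin{lemma}\label{incr}
Let $c_0,\theta\in(0,1)$ and let $u$ be a solution in $\overline B_1$ with $s\le1$. Assume that
\[
0<d\le M,\quad g(M)\ge c_0,\quad |Du(0)|>M+d,\quad h:=\theta\sqrt{Mg'(M)}\le\tfrac18 .
\]
Then there are $x,y\in\overline B_{1/4}$ with $|x-y|\le h$ and
\[
u(x)-u(y)\ge M|x-y|+\varepsilon\,dh,
\]
where $\varepsilon=\varepsilon(n,\Lambda,c_0,\theta)>0$.
\end{lemma}

\begin{proof}
Replacing $u$ by $u/M$ and $g(t)$ by $g(Mt)$, we assume $M=1$. In this proof $c,C$ depend on $n,\Lambda,c_0,\theta$, but not on $\varepsilon$. Notice that
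\begin{equation}\label{gh}
ch^2\le g'\le Ch^2\quad\text{in }[\tfrac12,4].
\end{equation}
We suppose that the conclusion is false and reach a contradiction for small $\varepsilon\le\frac1{16}$.

\emph{Step 1. A strict supersolution.} Let $\omega(r)=(1+d)r-\frac{d}{2h}r^2$, and for $x\in\overline B_{1/8}$ define
\[
q(x)=\min_{|y-x|\le h}\{u(y)+\omega(|x-y|)\},\qquad z=u-q .
\]
The function $q$ is Lipschitz. Since $\omega(r)\ge r+dr/2$ in $[0,h]$, our supposition gives $0\le z\le\varepsilon dh$ and excludes minimum points with $|x-y|=h$. Also $z(0)>0$, because $|Du(0)|>\omega'(0)$. For $x\in O=B_{1/8}\cap\{z>0\}$ every minimum point satisfies $0<|x-y|<h$. By compactness, near such an $x$ the function $q$ is the minimum of a family bounded in $C^2$. Thus $q$ is locally semiconcave in $O$.

Let $q$ be twice differentiable at $x\in O$, let $y$ be a minimum point, and write $x-y=r\nu$ with $r>0$, $|\nu|=1$. For small $\xi$,
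\[
q(x+\xi)\le u(y+\xi)+\omega(r),\qquad q(x+\xi)\le u(y)+\omega(|x+\xi-y|),
\]
with equality at $\xi=0$. Together with the minimality of $y$, this gives
\begin{equation}\label{jets}
\begin{gathered}
Dq(x)=Du(y)=\omega'(r)\nu,\qquad D^2q(x)\le D^2u(y),\\
q_{\nu\nu}(x)\le\omega''(r),\qquad u_{\nu\nu}(y)\ge-\omega''(r).
\end{gathered}
\end{equation}
Hence $\rho:=|Dq|\in[1,2]$. Subtracting the equation for $u$ at $y$ we find
\[
\tr(DA(Dq)D^2q)(x)\le g'(\rho)\big(q_{\nu\nu}(x)-u_{\nu\nu}(y)\big)\le-2g'(\rho)\frac dh\le-c\,dh .
\]

\emph{Step 2. Choice of a scale.} Let $Z(r)=\max_{\overline B_r}z$. Since $z(0)>0$, there is a largest $r\in\{2^{-j}:j\ge3\}$ with $Z(r/2)\ge Z(r)/4$. For this radius $Z(r)\le64\varepsilon dh\,r^2$. Choose $\bar x\in\overline B_{r/2}$ with $z(\bar x)=Z(r/2)$, and replace $u$ and $q$ by
\[
\tfrac2r\big(u(\bar x+\tfrac r2x)-q(\bar x)\big),\qquad\tfrac2r\big(q(\bar x+\tfrac r2x)-q(\bar x)\big),\qquad x\in\overline B_1 .
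\]
We keep the notation $z=u-q$ and now set $O=B_1\cap\{z>0\}$, $a=z(0)$. Then $0<a\le128\varepsilon dhr$, so that
\begin{equation}\label{resc}
q(0)=0,\quad z\le4a,\quad a\le16\varepsilon h,\quad\tr(DA(Dq)D^2q)\le-\frac{ca}{\varepsilon}\ \text{ a.e. in }O .
\end{equation}
Define
\[
\ell=16a|x|^2+\frac{4a}{h}|q|,\quad\zeta=z-\ell,\quad\varphi_k=(\zeta-k)_+,\quad S_k=\{\zeta>k\}\qquad(k>0).
\]
Each $\varphi_k$ is a test function in $O$, $\zeta(0)=a$, and $S_k\subset B_{1/2}\cap\{|u|<5h\}$. We use the notation of Lemma \ref{sob} with $K=0$ and $\bar\rho=2$; its assumptions hold by \eqref{gh}, with a smaller $c_0$. In $O$ we have $|PD\ell|+h|D\ell|\le Ca$.

\emph{Step 3. Energy estimate.} Set $\vartheta=1-\nu\cdot\nu_u$, $Y=\sigma-A(Dq)$ and $e=Y\cdot Dz$. By \eqref{id},
\[
e\ge(s-g(\rho))(t-\rho)+c(s+t)\vartheta .
\]
Distinguishing the cases $|t-\rho|\le\frac12$ and $|t-\rho|>\frac12$, we deduce from \eqref{gh} that
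\begin{equation}\label{e1}
h^2\min\{|t-\rho|^2,|t-\rho|\}\le Ce,\qquad|s-g(\rho)|\le C(h\sqrt e+e).
\end{equation}
Thus $|PY|\le s\sqrt{2\vartheta}\le C\sqrt e$ and $|Y\cdot\nu|\le|s-g(\rho)|+s\vartheta\le C(h\sqrt e+e)$. For small $\varepsilon$ it follows that
\[
|Y\cdot D\ell|\le Ca\sqrt e+C\varepsilon e\le\tfrac12e+Ca^2 .
\]
Since $\int\sigma\cdot D\varphi_k\,dx=0$, we get
\begin{equation}\label{cacc1}
\frac12\int_{S_k}e\,dx+\int A(Dq)\cdot D\varphi_k\,dx\le Ca^2|S_k| .
\end{equation}
By \eqref{super} and \eqref{resc}, the second integral is at least $\frac{ca}\varepsilon\int\varphi_k\,dx$.

By \eqref{flux}, $|S_k\cap\{t\ge\frac12\}|\le Ch$. By \eqref{e1} and \eqref{cacc1}, $|S_k\cap\{t<\frac12\}|\le C\varepsilon^2|S_k|$. Hence $|S_k|\le Ch$ for small $\varepsilon$, and \eqref{cacc1} gives
\begin{equation}\label{small}
\int\varphi_k\,dx\le C\varepsilon\,ah .
\end{equation}
On the other hand $Dz=t(\nu_u-\nu)+(t-\rho)\nu$, and $t\le4+Ce/h^2$ by \eqref{e1}. Since $a\le h$,
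\[
|PDz|+h|Dz|\le C\sqrt{te}+h|t-\rho|\le C\Big(\sqrt e+\frac eh\Big)\le C\Big(a+\frac ea\Big).
\]
With \eqref{cacc1} this gives $\N(\varphi_k)\le Ca|S_k|$. Lemma \ref{dg} yields $\int\varphi_{a/2}\,dx\ge c\,ah$, which contradicts \eqref{small} for small $\varepsilon$.
\end{proof}

\begin{lemma}[stability of the Lipschitz constant]\label{key}
Let $u,v$ be solutions in $\overline B_r$, with $|Dv|\le L$. Set $w=u-v$ and $E=(A(Du)-A(Dv))\cdot Dw$. Assume that
\begin{equation}\label{hyp}
\int_{B_r\cap\{\lambda<w<\lambda'\}}E\,dx\le\delta\,r^{n-1}(\lambda'-\lambda)\qquad\text{for all }\lambda<\lambda' .
\end{equation}
Then $g(|Du(0)|)\le g(L)+C\delta$, with $C=C(n,\Lambda)$.
\end{lemma}

\begin{proof}
In this proof $c,C$ depend only on $n$ and $\Lambda$.

\emph{Step 1. Normalization.} By scaling we take $r=1$, and we may assume $s(0)>g(L)$. Let $\bar x$ be a maximum point of $(1-|x|)^{n-1}(s(x)-g(L))$, and set $\gamma=s(\bar x)-g(L)$, $\bar r=(1-|\bar x|)/2$. In $B_{\bar r}(\bar x)$ we have $s\le g(L)+2^{n-1}\gamma$, and \eqref{hyp} holds with $\delta\bar r^{1-n}$ in place of $\delta$. Moreover $s(0)-g(L)\le(2\bar r)^{n-1}\gamma$. After rescaling this ball, it is enough to prove that
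\[
s(0)=g(L)+\gamma,\quad s\le g(L)+2^{n-1}\gamma\ \text{ in }\overline B_1\qquad\Longrightarrow\qquad\alpha:=\delta/\gamma\ge c .
\]
We may assume $\alpha\le1$. Replacing $g(t)$ by $\beta_1g(\beta_2t)$ and $u,v,L$ by $u/\beta_2,v/\beta_2,L/\beta_2$ does not change $\alpha$. So we may also assume
\[
g(L)+2^n\gamma=1,\qquad g(1)=g(L)+\gamma/2 .
\]
Set $m=1-L\in(0,1]$ and $M^*=g^{-1}(1)$. Then $2^{-n-1}\le g(1)<1$ and $\max t<M^*$. By \eqref{g2}, $g(1)-g(t)\le2\Lambda(1-t)_+$. Therefore
\begin{equation}\label{f1}
\gamma\le Cm,\qquad1-s\le2^n\gamma+2\Lambda(1-t)_+,\qquad s\ge c\ \text{ where }t\ge\tfrac12 .
\end{equation}
We also have
\begin{equation}\label{f2}
\gamma\le2\Lambda m\,g'(1)\ \text{ if }m\le\tfrac12,\qquad\qquad1-1/M^*\le Cm .
\end{equation}
The first inequality follows from \eqref{H}. The second is obvious if $m>\frac12$. Otherwise it follows from the first one and from
\[
2^n\gamma\ge g(M^*)-g(1)\ge\Lambda^{-1}g'(1)\min\{M^*-1,1\}.
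\]
We define a thickness $h$ and an amplitude $a$ by
\[
h=\kappa\sqrt{\gamma/m},\qquad a=mh .
\]
By \eqref{f2} there is $C_0=C_0(n,\Lambda)\ge1$ with $3(1-1/M^*)\le C_0m$. By \eqref{f1} we can fix $\kappa=\kappa(n,\Lambda)\in(0,1)$ such that $h\le1/(64C_0)$. Notice that
\begin{equation}\label{f3}
\gamma=\kappa^{-2}ah,\qquad\gamma^2\le C\gamma m\le Ca^2 .
\end{equation}

\emph{Step 2. A large increment.} Let $g(M')=g(1)+\gamma/4$. Since $\int_1^{M'}(t-L)^{-2}dt\le1/m$, there is $M\in[1,M']$ with
\[
(M-L)^2g'(M)\ge m\gamma/4 .
\]
By \eqref{g1}, $(M-L)g'(M)\le2\Lambda\gamma$. As $M-L\ge mM$, it follows that $Mg'(M)\le2\Lambda\gamma/m$. For $d=(M-L)/(16\Lambda^2)$ we also get $g(M+d)\le g(M)+\gamma/8<s(0)$. Lemma \ref{incr}, with $\theta=\kappa/\sqrt{2\Lambda}$, provides $x_0,y_0\in\overline B_{1/4}$ and $c_1=c_1(n,\Lambda)\in(0,1]$ such that
\begin{equation}\label{pair}
|x_0-y_0|\le h,\qquad u(x_0)-u(y_0)\ge|x_0-y_0|+c_1a .
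\end{equation}

\emph{Step 3. A distance function.} Fix a smooth function $\eta$ on $[0,3]$ with $\eta(0)=0$, $0\le\eta'\le2$ and $\eta=1$ in $[1,3]$. Define $U$ on $[0,3h]$ by
\[
U(h)=u(y_0),\qquad\log g(U'(r))=\eta(r/h)\log g(1).
\]
Then $1\le U'\le U'(0)=M^*$, and $U'=1$ in $[h,3h]$. Let $b$ be the inverse of $U$, extended to $\R$ by the constants $0$ and $3h$. Set $f=b(u)$ and, in $\overline B_{1/2}$,
\[
q(x)=\min_{y\in\overline B_1}\{f(y)+|x-y|\},\qquad z=f-q .
\]
We have $0\le q\le f\le3h$, and $Df=\tau\nu_u$ with $0\le\tau\le t<M^*$. A minimum point $y$ satisfies $(f(x)-f(y))/M^*\le|x-y|\le3h$. In particular $y\in B_1$. From this and \eqref{pair} we obtain
\[
0\le z\le3h(1-1/M^*)\le C_0a,\qquad z(x_0)\ge c_1a .
\]

Let $O=B_{1/2}\cap\{z>0\}$. For $x\in O$ the minimum points satisfy $|x-y|\ge z(x)/M^*$, so $q$ is locally semiconcave in $O$. Clearly $f(y)<3h$. Also $f(y)>0$. Otherwise, since $\max t<U'(0)$, the Lipschitz constant of $f$ near $y$ would be less than $1$, and moving $y$ towards $x$ would lower the minimum. So $f$ is smooth near $y$, and $u=U(f)$ there. As in \eqref{jets}, at a point $x\in O$ of twice differentiability,
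\[
Dq(x)=Df(y)=\nu,\quad|\nu|=1,\quad D^2q(x)\le D^2f(y),\quad q_{\nu\nu}(x)\le0\le f_{\nu\nu}(y).
\]
With $P=I-\nu\otimes\nu$, the equation for $u$ at $y$ reads
\[
g(U')\tr(PD^2f)+g'(U')(U'f_{\nu\nu}+U'')=0 .
\]
Consequently
\[
\tr(PD^2q)\le-(\log g(U'))'\le K:=\frac{2|\log g(1)|}{h}\le\frac{C\gamma}h\le Ca ,
\]
and $\tr(DA(Dq)D^2q)\le g(1)K$. Thus Lemma \ref{sob} applies with $\bar\rho=1$ and with $g(1)K$ in place of $K$. In particular, every test function $\psi$ in $O$ satisfies
\begin{equation}\label{sup2}
\int(\nu\cdot D\psi+K\psi)\,dx\ge0,\qquad\int\exp(-Kq)\,\nu\cdot D\psi\,dx\ge0 .
\end{equation}
The second inequality is the first one applied to $\exp(-Kq)\psi$. Notice that $c\le\exp(-Kq)\le1$.

\emph{Step 4. Energy estimate.} Define
\[
\ell=16C_0a|x-x_0|^2,\quad\zeta=z-\ell,\quad\varphi_k=(\zeta-k)_+,\quad S_k=\{\zeta>k\}\qquad(k>0).
\]
Each $\varphi_k$ is a test function in $O$, $\varphi_k\le C_0a$ and $S_k\subset B_{1/4}(x_0)$. In $S_k$ we have
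\begin{equation}\label{Dl}
|D\ell|\le8C_0a\le m/8,\qquad\nu\cdot D\zeta\le\tau-1+m/8 .
\end{equation}
From $\int\sigma\cdot D\varphi_k\,dx=0$ we get $\int_{S_k}s\tau\,dx\le2|S_k|$. The second inequality in \eqref{sup2} gives $\int_{S_k}\exp(-Kq)(\tau-\frac78)\,dx\ge0$. Since $\tau\le\frac12+Cs\tau$ by \eqref{f1}, these two facts and \eqref{flux} imply
\begin{equation}\label{vol}
\int_{S_k}\tau\,dx\le C|S_k|,\qquad|S_k|\le C\int_{B_{1/2}}s\tau\,dx\le Ch .
\end{equation}

Set
\[
\vartheta=1-\nu\cdot\nu_u,\qquad Y=\sigma-\nu,\qquad e=(1-s)(1-\tau)_++(s+\tau)\vartheta .
\]
If $s+\tau<\frac12$ then $e\ge\frac14$; hence $\vartheta\le8e$ in all cases. By \eqref{f1}, \eqref{f3} and $\tau\le t$,
\begin{equation}\label{Y}
|Y|^2=(1-s)^2+2s\vartheta\le C(e+a^2).
\end{equation}
By \eqref{id}, $Y\cdot Dz=e-(1-s)(\tau-1)_+$. Where $\tau>1$ we have $1-s\le2^n\gamma$ and, by \eqref{f2}, $\tau-1\le Cm\tau$. Therefore
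\begin{equation}\label{point}
Y\cdot D\zeta\ge\tfrac12e-Ca^2(1+\tau)\qquad\text{in }S_k .
\end{equation}
Since $\int Y\cdot D\varphi_k\,dx=-\int\nu\cdot D\varphi_k\,dx$ and $K\varphi_k\le Ca^2$, we arrive at
\begin{equation}\label{cacc2}
\frac12\int_{S_k}e\,dx+\int(\nu\cdot D\varphi_k+2K\varphi_k)\,dx\le Ca^2|S_k| ,
\end{equation}
where both integrals are nonnegative.

The tangential derivatives satisfy $|PDz|\le\tau\sqrt{2\vartheta}\le a\tau+e/a$. For the normal derivative, \eqref{sup2}, \eqref{Dl} and \eqref{vol} give
\[
\int|\nu\cdot D\varphi_k|\,dx\le2\int(\nu\cdot D\varphi_k)_+\,dx+K\int\varphi_k\,dx\le Cm|S_k| .
\]
As $hm=a$, we conclude that $\N(\varphi_k)\le Ca|S_k|$. From now on we fix $k=c_1a/2$ and write $\varphi=\varphi_k$, $S=S_k$. By Lemma \ref{dg},
\begin{equation}\label{fat}
\int\varphi\,dx\ge c\,ah,\qquad\N(\varphi)\le Cah,\qquad|S|\le Ch,\qquad\int_Se\,dx\le Ca^2h .
\end{equation}

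\emph{Step 5. The slabs between levels of $w$ are small.} For $\lambda\in\R$ let $W_\lambda=S\cap\{|w-\lambda|\le a\}$. We prove that
\begin{equation}\label{slab}
|W_\lambda|\le C\alpha h,\qquad\int_{W_\lambda}|Dw|\,dx\le C\alpha a .
\end{equation}
Let $t'=|Dv|\le L<1$ and $V=Dv-t'\nu_u$. Then $|V|\le2$ and, by \eqref{id},
\begin{equation}\label{V}
Dw=(t-t')\nu_u-V,\qquad E\ge(s-g(t'))(t-t')+\tfrac12s|V|^2 .
\end{equation}
We claim that
\begin{equation}\label{claim}
1-t-\frac m8\ge c\,(m+|Dw|)-C\,\frac E\gamma .
\end{equation}

Suppose first that $t\ge1-m/2$. Then $s\ge c$, $t-t'\ge m/2$, and $s-g(t')\ge g(L+m/2)-g(L)\ge c\gamma$ by \eqref{g3}. So $E\ge c\gamma(t-t')\ge c\gamma^2$, and
\[
m+|Dw|\le3(t-t')+C\sqrt E\le CE/\gamma .
\]
The left hand side of \eqref{claim} is at least $-(t-t')\ge-CE/\gamma$, and \eqref{claim} follows.

Suppose next that $t<1-m/2$. Then $m\le2(1-t)$ and the left hand side of \eqref{claim} is at least $\frac34(1-t)$. It is enough to show that $|Dw|\le C(1-t)+CE/\gamma$. This is obvious if $t\le\frac78$, since $|Dw|\le2$. If $t>\frac78$, then $m<\frac14$, $|V|\le C\sqrt E\le C(m+E/\gamma)$ and $t'-t\le1-t$. Finally, either $t-t'\le m$, or
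\[
s-g(t')\ge g(t)-g(t-m)\ge\Lambda^{-1}mg'(1)\ge c\gamma
\]
by \eqref{f2}, in which case $t-t'\le CE/\gamma$. This proves \eqref{claim}.

We now use the second inequality in \eqref{sup2} with $\psi=\varphi\chi$, where $\chi=\exp(-|w-\lambda|/(Na))$. By \eqref{Dl} and $\tau\le t$,
\[
0\le\int_S\exp(-Kq)\,\chi\,\Big(t-1+\frac m8+\frac{C_0}N|Dw|\Big)\,dx .
\]
For $N=N(n,\Lambda)$ large, \eqref{claim} and \eqref{hyp} give
\[
\int_S\chi\,(m+|Dw|)\,dx\le\frac C\gamma\int_{B_1}\chi E\,dx\le\frac C\gamma\,2Na\,\delta\le C\alpha a .
\]
Since $\chi\ge c$ in $W_\lambda$ and $a/m=h$, we obtain \eqref{slab}.

\emph{Step 6. The levels of $w$ are almost parallel to those of $q$.} We prove that
\begin{equation}\label{tang}
\int_{W_\lambda}\varphi\,|PDw|\,dx\le C\sqrt\alpha\,a^2h .
\end{equation}
By \eqref{hyp} and \eqref{f3}, $\int_{W_\lambda}E\,dx\le2a\alpha\gamma\le Ca^2h$. At each point of $S$ either $s\ge c$, or $s,t<\frac12$ and then $e\ge\frac14$. So \eqref{V} gives $|V|^2\le C(E+e)$. Since $|t-t'|\le1+(t-1)_+$ and $\vartheta\le8e$,
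\begin{equation}\label{PDw}
|PDw|\le|V|+|t-t'|\sqrt{2\vartheta}\le C\sqrt{E+e}+(t-1)_+\sqrt{2\vartheta}.
\end{equation}
To estimate the last term we introduce
\[
H_\lambda=\min\Big\{\frac{(w-\lambda+a)_+}{2a},\,1\Big\}.
\]
By $\dv\sigma=0$ and \eqref{sup2}, $\int Y\cdot D(\varphi H_\lambda)\,dx\le K\int\varphi\,dx\le Ca^2h$. By \eqref{point} and \eqref{vol}, $\int H_\lambda\,Y\cdot D\varphi\,dx\ge-Ca^2h$. Hence
\begin{equation}\label{YDw}
\int_{W_\lambda}\varphi\,Y\cdot Dw\,dx\le Ca^3h .
\end{equation}
From \eqref{V} we compute
\[
Y\cdot Dw=(t-t')\vartheta-(t-t')(1-s)-Y\cdot V .
\]
The first term is at least $(t-1)_+\vartheta-\vartheta$. The product $(t-t')(1-s)$ is at most $2^n\gamma|Dw|$ if $t\ge L$. It is at most $e/m$ if $t<L$, because then $t-t'\le 1$ and $1-\tau\ge m$. Using also \eqref{Y} we get
\[
(t-1)_+\vartheta\le Y\cdot Dw+C\Big(\frac em+E+a^2+\gamma|Dw|\Big).
\]
We multiply by $\varphi\le C_0a$ and integrate. By \eqref{fat}, \eqref{slab} and \eqref{YDw},
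\[
\int_{W_\lambda}\varphi\,(t-1)_+\vartheta\,dx\le C\,\frac{a^3h}m=Ca^2h^2 .
\]
Since $(t-1)_+\le|Dw|$, \eqref{PDw}, \eqref{slab} and the Cauchy--Schwarz inequality give
\[
\int_{W_\lambda}\varphi|PDw|\,dx\le Ca\,(\alpha h)^{\frac12}(a^2h)^{\frac12}+C(\alpha a^2)^{\frac12}(a^2h^2)^{\frac12},
\]
which is \eqref{tang}.

\emph{Step 7. Cutting along the levels of $w$.} Given an integer $J\ge2$, we choose quantiles $\lambda_1\le\dots\le\lambda_{J-1}$ of $w$ in $S$, and put $\lambda_0=-\infty$, $\lambda_J=+\infty$, so that
\[
|S\cap\{\lambda_j<w<\lambda_{j+1}\}|\le|S|/J,\qquad j=0,\dots,J-1 .
\]
With $H_{-\infty}=1$ and $H_{+\infty}=0$, the functions $\psi_j=\varphi\,(H_{\lambda_j}-H_{\lambda_{j+1}})$ are test functions with sum $\varphi$. By \eqref{fat} and \eqref{slab}, $|\{\psi_j>0\}|\le C(J^{-1}+\alpha)h$. The second integral in the definition of $\N$ is linear. Hence, by \eqref{fat}, \eqref{slab} and \eqref{tang},
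\begin{align*}
\sum_{j=0}^{J-1}\N(\psi_j)&\le\N(\varphi)+\frac1a\sum_{j=1}^{J-1}\int_{W_{\lambda_j}}\varphi\,\big(|PDw|+h|Dw|\big)\,dx\\
&\le C(1+J\sqrt\alpha)\,ah .
\end{align*}
We apply \eqref{sobolev} to each $\psi_j$ and sum:
\[
c\,ah\le\int\varphi\,dx\le C\,(J^{-1}+\alpha)^{\frac1n}(1+J\sqrt\alpha)\,ah .
\]
If $\alpha\le J^{-2}$, this gives $c\le CJ^{-1/n}$, which is false for a large $J=J(n,\Lambda)$. Thus $\alpha>J^{-2}$ for this $J$, as required.
\end{proof}

\begin{lemma}\label{apriori}
Let $g$ be regular, $\mu\in L^\infty(B_R)$, and let $u\in W^{1,2}(B_R)$ solve \eqref{eq} in $B_R$. Then \eqref{main} holds at $x=0$, with $C=C(n,\Lambda)$.
\end{lemma}

\begin{proof}
Since $g$ is regular, the classical theory applies (see \cite[Chapter 8]{Gi}). Solutions with bounded data are locally $C^{1,\beta}$, with bounds in terms of $g$, of the $L^2$ norm of the gradient and of the $L^\infty$ norm of the datum. They are smooth in any open set where the datum vanishes.

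Choose $r_0\in(R/4,R/2)$ such that the ball $B=B_{r_0}$, with outer normal $\mathbf n$, satisfies
\[
\int_{\partial B}|\sigma|\,d\mathcal H^{n-1}\le\frac4R\int_{B_R}|\sigma|\,dx .
\]
For $j\ge0$ let $r_j=2^{-j}r_0$ and $b_j=\mu(B_{r_j})/\mathcal H^{n-1}(\partial B)$. Let $u_j\in W^{1,2}(B)$ solve the Neumann problem
\[
\int_BA(Du_j)\cdot D\psi\,dx=\int_{B\setminus B_{r_j}}\psi\,d\mu+\int_{\partial B}(\sigma\cdot\mathbf n+b_j)\,\psi\,d\mathcal H^{n-1}
\]
for all $\psi\in W^{1,2}(B)$. The right hand side vanishes on constants, so $u_j$ exists by the direct method. It solves the homogeneous equation in $B_{r_j}$. We put $u_{-1}=0$ and $L_j=\sup_{B_{r_{j+1}}}|Du_j|$ for $j\ge-1$.

Let $w=u_j-u_{j-1}$. We test the difference of the two problems with $\min\{(w-\lambda)_+,\lambda'-\lambda\}$ and find
\[
\int_{B\cap\{\lambda<w<\lambda'\}}\big(A(Du_j)-A(Du_{j-1})\big)\cdot Dw\,dx\le m_j(\lambda'-\lambda),
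\]
where
\[
m_0=|\mu|(B)+\int_{\partial B}|\sigma|\,d\mathcal H^{n-1},\qquad m_j=2|\mu|(B_{r_{j-1}})\quad(j\ge1).
\]
Lemma \ref{key}, applied in the balls $B_{r_j/4}(x)$ with $x\in B_{r_{j+1}}$, gives
\[
g(L_j)\le g(L_{j-1})+C\,m_j\,r_j^{1-n}.
\]
Summing over the scales we obtain, for every $j$,
\[
g(|Du_j(0)|)\le\frac C{|B_R|}\int_{B_R}|\sigma|\,dx+C\sum_{i=0}^\infty\frac{|\mu|(B_{r_i})}{r_i^{n-1}} .
\]
The series is at most $C\,\I^\mu(0,R)$, because $2r_0\le R$. By the strong monotonicity of $A$, $Du_j\to Du$ in $L^2(B)$. The data of the $u_j$ are uniformly bounded, so the $C^{1,\beta}$ estimate gives $Du_j(0)\to Du(0)$.
\end{proof}

\section{Proofs of the results of Section \ref{S2}}\label{S6}

Two lemmas allow us to pass to the limit.

\begin{lemma}\label{limit}
Let $0\le s_k\to s$ in $L^1_{\rm loc}(\Omega)$ and let $\mu_k,\mu$ satisfy \eqref{limsup}. Assume that \eqref{main} holds with $s_k,\mu_k$ in place of $g(|Du|),\mu$, for a.e. $x$ and all $R<\operatorname{dist}(x,\partial\Omega)$, with $C$ independent of $k$. Then the same is true for $s,\mu$.
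\end{lemma}

\begin{proof}
Along a subsequence $|\mu_k|\rightharpoonup\bar\mu$ locally, and $\I^{\bar\mu}\le\I^\mu$ by \eqref{limsup}. For fixed $R$, $\I^{\mu_k}(\cdot,R)$ is the convolution of $|\mu_k|$ with an integrable kernel supported in $\overline B_R$. It therefore converges to $\I^{\bar\mu}(\cdot,R)$ in $L^1_{\rm loc}(\{\operatorname{dist}(\cdot,\partial\Omega)>R\})$. This proves the inequality for a.e. $x$ and all rational $R$. The other radii are obtained by approximation from below.
\end{proof}

The next lemma is a version of the level set estimates of B\'enilan et al.\ \cite{B6}. We write $T_\tau w=\max\{-\tau,\min\{w,\tau\}\}$ and $n'=n/(n-1)$.

\begin{lemma}\label{marc}
Let $g$ satisfy \eqref{H} with $g(1)\le N$, let $\Omega$ be bounded, and let $w\in W_0^{1,1}(\Omega)$ satisfy
\[
\int_{\{|w|<\tau\}}G(|Dw|)\,dx\le N\tau\qquad\forall\,\tau\ge1 .
\]
Then there are $\beta=\beta(n,\Lambda)>0$ and $C=C(n,\Lambda,N,|\Omega|)$ such that
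\[
|\{|w|\ge\tau\}|\le Cg(\tau)^{-n'}\quad(\tau\ge1),\qquad|\{g(|Dw|)>\lambda\}|\le C\lambda^{-1-\beta}\quad(\lambda>0).
\]
\end{lemma}

\begin{proof}
By \eqref{g2}, $g(t_1)t_2\le\varepsilon G(t_1)+C_\varepsilon G(t_2)$ for every $\varepsilon>0$. For $\psi=G(|T_\tau w|)$ the Sobolev inequality then gives $\|\psi\|_{L^{n'}}\le C\varepsilon\|\psi\|_{L^1}+C_\varepsilon N\tau$. For small $\varepsilon$ we obtain $G(\tau)|\{|w|\ge\tau\}|^{1/n'}\le C\tau$, which is the first estimate.

Define $\beta$ by $(1-2\Lambda\beta)n'=1+\beta$. It is enough to consider large values of the form $\lambda=g(t)$. For $\tau=\lambda^{-\beta}t$ we have $g(\tau)\ge\lambda^{1-2\Lambda\beta}\ge N$, hence $\tau\ge1$, and
\[
|\{|Dw|>t\}|\le Cg(\tau)^{-n'}+N\tau/G(t)\le C\lambda^{-1-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
It is enough to argue in an open set $\Omega'\Subset\Omega$. Let $u_k,\sigma_k,\mu_k$ be the mollifications of $u$, $\sigma=A(Du)$ and $\mu$ at scale $1/k$. For large $k$ we have $-\dv\sigma_k=\mu_k$ in $\Omega'$ and $\max_{\overline{\Omega'}}|\sigma_k|<\sup g$.

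The function $g$ is a locally uniform limit of regular functions with the same $\Lambda$. Indeed, we may replace $g'(t)$ by $g'(\min\{\max\{t,\varepsilon\},1/\varepsilon\})$, mollify in the variable $\log t$, and integrate from $0$. Let $G^*$ denote the Young conjugate of $G$. The conjugates of the approximating integrands converge to $G^*$ locally uniformly in $[0,\sup g)$. So we can choose regular functions $g_k\to g$, with corresponding $G_k$ and $A_k$, such that
\[
|G_k(|Du_k|)-G(|Du_k|)|+|G_k^*(|\sigma_k|)-G^*(|\sigma_k|)|\le1/k\qquad\text{in }\Omega' .
\]
Set
\[
\Phi_k(x,\xi)=G_k(|\xi|)-\sigma_k(x)\cdot\xi+G_k^*(|\sigma_k(x)|)\ge0 .
\]
For a.e. $x$, the convex functions $\Phi_k(x,\cdot)$ converge locally uniformly to a nonnegative strictly convex function which vanishes only at $Du(x)$. In particular $\Phi_k(x,Du_k)\to0$ a.e. By Young's and Jensen's inequalities, $\Phi_k(x,Du_k)-1/k$ is bounded above by the mollification of $2G(|Du|)+2G^*(|\sigma|)=2|Du|\,g(|Du|)$. This function is locally integrable by \eqref{g2}. Hence $\int_{\Omega'}\Phi_k(x,Du_k)\,dx\to0$.

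Let $w_k$ minimize
\[
\int_{\Omega'}\big\{\Phi_k(x,Du_k+Dw)+G_k(|w|)\big\}\,dx,\qquad w\in W^{1,2}_0(\Omega'),
\]
and let $v_k=u_k+w_k$. Comparison with $w=0$ shows that the minimum tends to $0$. Along a subsequence $\Phi_k(x,Dv_k)\to0$ a.e., and so $Dv_k\to Du$ a.e. by convexity. By \eqref{g2},
\begin{equation}\label{split}
g_k(t)\le g_k(\tau)+CG_k(t)/\tau\qquad\forall\,t,\tau>0 .
\end{equation}
Taking $\tau$ small we see that $g_k(|w_k|)\to0$ in $L^1(\Omega')$. The Euler equation is
\[
-\dv A_k(Dv_k)=\tilde\mu_k:=\mu_k-g_k(|w_k|)\operatorname{sign}w_k .
\]
The measures $\tilde\mu_k$ satisfy \eqref{limsup} in $\Omega'$. By the maximum principle $g_k(|w_k|)\le\sup_{\Omega'}|\mu_k+\dv A_k(Du_k)|$, so each $\tilde\mu_k$ is bounded. Lemma \ref{apriori} therefore applies to $v_k$ in every ball contained in $\Omega'$, with $C=C(n,\Lambda)$.

In view of Lemma \ref{limit}, it remains to prove that $g_k(|Dv_k|)\to g(|Du|)$ in $L^1(\Omega')$. We test the Euler equation with $T_\tau w_k$ and use the convexity of $G_k$. For $\tau\ge1$ we get, with $N$ independent of $k$,
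\[
\int_{\{|w_k|<\tau\}}G_k(|Dv_k|)\,dx\le\int_{\Omega'}G_k(|Du_k|)\,dx+\tau|\mu_k|(\Omega')\le N\tau .
\]
By \eqref{g2} a bound of the same form holds for $G_k(|Dw_k|)$. Lemma \ref{marc} shows that the functions $g_k(|Dw_k|)$ are equi-integrable. So are the functions $g_k(|Du_k|)$, by \eqref{split} with $\tau$ large. Since $g_k(|Dv_k|)\le Cg_k(|Du_k|)+Cg_k(|Dw_k|)$, Vitali's theorem gives the required convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The kernel $|x|^{1-n}$ belongs to $L^{n',\infty}(\R^n)$, so that $\I^\mu(x,R)\le C(n)\|\mu\|_{L^{n,1}(B_R(x))}$. By Theorem \ref{T}, $g(|Du|)$ is locally bounded. Since $g(t)\to+\infty$ as $t\to+\infty$, so is $|Du|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The first assertion follows from Theorem \ref{T} and Lemma \ref{limit}. For the second we argue as in \cite{BG,B6}. Extend $\mu$ by zero and let $\mu_k$ be its mollifications. Since $G$ is superlinear, the functional $\int_\Omega\{G(|Dv|)-\mu_kv\}\,dx$ has a minimizer $u_k\in W_0^{1,1}(\Omega)$. By \eqref{g2}, the Euler equation can be tested with every function of finite energy in $W^{1,1}_0(\Omega)$. The choice $T_\tau u_k$ gives
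\[
\int_{\{|u_k|<\tau\}}G(|Du_k|)\,dx\le\tau|\mu|(\Omega).
\]
Thus, for each $\tau$, the functions $T_\tau u_k$ form a relatively weakly compact set in $W_0^{1,1}(\Omega)$. By Lemma \ref{marc}, the measures of $\{|u_k|\ge\tau\}$ and $\{|Du_k|>t\}$ tend to $0$ as $\tau,t\to\infty$, uniformly in $k$. Hence a subsequence of $u_k$ converges a.e. to a finite function $u$, and $T_\tau u\in W_0^{1,1}(\Omega)$.

Given $\varepsilon,t>0$, there is $c>0$ such that $(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge c$ whenever $|\xi|,|\xi'|\le t$ and $|\xi-\xi'|\ge\varepsilon$. Testing with $T_\tau(u_k-u_l)$ we find
\begin{align*}
|\{|Du_k-Du_l|\ge\varepsilon\}|&\le|\{|Du_k|>t\}|+|\{|Du_l|>t\}|\\
&\quad+|\{|u_k-u_l|\ge\tau\}|+2\tau|\mu|(\Omega)/c .
\end{align*}
Choosing first $t$ large and then $\tau$ small, we see that $Du_k$ is a Cauchy sequence in measure. A further subsequence converges a.e. to a field $Du$, which satisfies $DT_\tau u=Du$ a.e. in $\{|u|<\tau\}$. By Lemma \ref{marc} the fields $A(Du_k)$ are equi-integrable, so they converge to $A(Du)$ in $L^1(\Omega)$. Thus $u$ is an approximable solution.
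\end{proof}

\end{document}
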